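\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\E{\mathbf{E}}
\def\P{\mathbf{P}}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\1{\mathbf{1}}
\def\DC{\mathcal{D}}
\def\QC{\mathcal{Q}}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ep{\epsilon}
\def\ka{\kappa}
\def\la{\lambda}
\def\si{\sigma}
\def\om{\omega}
\def\Ga{\Gamma}
\def\La{\Lambda}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Ran}{\operatorname{Ran}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}
\title{Completeness of wave operators for almost periodic and random time-dependent potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study scattering for the equation $i\dot\psi=(-\Delta/2+V(t,x))\psi$ in $\R^d$, where $V$ is short-range
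in space and stationary in time, for instance quasi-periodic, almost periodic or Markovian.
For static and time-periodic potentials the two wave operators are known to have the same range.
We show that this fails for a smooth quasi-periodic short-range potential in every dimension $d\ge 3$.
For potentials of order $|x|^{-\rho}$ with gradient of order $|x|^{-\rho-1}$, $\rho>1$, we find the critical
rate of decay. The ranges coincide almost surely if $\rho>2(d-1)/(d+1)$, and there are almost periodic
counterexamples below this value. Thus completeness holds for this whole class if and only if $d\le 3$.
No smallness, mixing or Diophantine conditions are needed. As an application we prove complete ionization
by Markovian potentials, including low dimensions and potentials with infinitely many bound states.
\end{abstract}

\section{Introduction}

Recall that a bounded measurable real function $V(t,x)$ on $\R\times\R^d$ defines the unitary propagator
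$U(t,s)$ in $L^2(\R^d)$ of the Schr\"odinger equation
\begin{equation}
\label{eqSch}
i\dot\psi(t)=(H_0+V(t))\psi(t), \qquad H_0=p^2/2, \quad p=-i\nabla .
\end{equation}
The potential is called {\it short-range} if
\begin{equation}
\label{eqshort}
|V(t,x)|\le C\jp{x}^{-\rho}, \qquad \jp{x}=(1+|x|^2)^{1/2},
\end{equation}
with some $\rho>1$. We shall call it {\it regular of order} $\rho$ if it is continuously differentiable in $x$ and
\begin{equation}
\label{eqreg}
|V(t,x)|+\jp{x}|\nabla V(t,x)|\le C\jp{x}^{-\rho}.
\end{equation}
For short-range potentials the wave operators
\begin{equation}
\label{eqwave}
W_{\pm}=\operatorname*{s-lim}_{t\to\pm\infty}U(0,t)e^{-itH_0}
\end{equation}
exist and are isometric. They are said to be {\it complete} if
\begin{equation}
\label{eqcompl}
\Ran W_+=\Ran W_-,
\end{equation}
or equivalently, if the scattering operator $W_+^*W_-$ is unitary. This means that a solution is free in the
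remote past if and only if it is free in the remote future, so that an incoming particle cannot be captured.

The question of when \eqref{eqcompl} holds for time-dependent potentials is one of the basic problems
formulated at the beginning of Yajima's paper \cite{Yaj}. For static potentials it holds for all $\rho>1$,
see \cite{Agmon}. This was extended to potentials periodic in time by Yajima \cite{Yaj}, Howland \cite{How},
and Kitada and Yajima \cite{KiYa}. Some recurrence in time is needed: Yafaev \cite{Yaf} showed that a
potential which changes more and more slowly can violate unitarity.

Between these two situations lie the {\it stationary} potentials
\begin{equation}
\label{eqstat}
V_{\om}(t,x)=v(\theta_t\om,x),
\end{equation}
where $\theta_t$ is a measurable measure-preserving flow on a probability space $(\Omega,\P)$ and $v$ is
jointly measurable. The constants in \eqref{eqshort} and \eqref{eqreg} are then taken independent of $\om$.
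This class contains the quasi-periodic potentials, for which $\Omega$ is the torus of phases, the almost
periodic ones, for which $\Omega$ is the hull with its Haar measure, and the potentials driven by
stationary Markov processes. The method of the periodic case does not apply to it. Already for two
incommensurate frequencies the thresholds of the Floquet operator are dense in $\R$, see the discussion in \cite{SoWu}.

This paper has two aims. The first is to prove that \eqref{eqcompl} holds almost surely for any
stationary potential that is regular of order $\rho>1$ with
\begin{equation}
\label{eqcrit}
\rho>\rho_d=\frac{2(d-1)}{d+1}.
\end{equation}
One can add a measurable term of order $|x|^{-\si}$, $\si>2d/(d+1)$ (Theorem \ref{thcompl}).
In particular, this covers all short-range potentials for $d=1$ and all regular short-range potentials
for $d\le 3$. For a wide class of Markovian potentials we deduce that $W_{\pm}$ themselves are unitary
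(Theorem \ref{thMarkov}).

The second aim is to show that restrictions of this kind are necessary. For $d\ge 3$ and
\begin{equation}
\label{eqqprange}
1<\rho<\frac{4d-2}{2d+3}
\end{equation}
we construct a smooth quasi-periodic potential satisfying \eqref{eqshort} for which \eqref{eqcompl} fails at
every value of the phases (Theorem \ref{thqp}). So the theorem on periodic potentials does not extend to three
frequencies in $\R^3$. For $d\ge 4$ and any $\rho\in(1,\rho_d)$ we construct an almost periodic counterexample
that is regular of order $\rho$ (Theorem \ref{thsharp}). Hence the exponent \eqref{eqcrit} is sharp.

The value of $\rho_d$ has the following heuristic explanation. A particle held by the potential at a distance
$R$ has momentum of order $R^{-\rho/2}$. It needs the time $R^{1+\rho/2}$ to get there, and the number of
quantum states available to it is of order $R^{d(1-\rho/2)}$. A stationary potential that captures one particle
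must capture particles at a positive rate. There is no room for them if $d(1-\rho/2)<1+\rho/2$, which is
\eqref{eqcrit}. In classical mechanics this reasoning, based on Liouville's theorem, goes back to Schwarzschild's
capture theorem, cf. Section XI.2 of \cite{RS}.

The closest earlier results known to us concern fast decay. For finite sums of periodic potentials,
Soffer and Wu \cite{SoWu} obtain local decay and Strichartz estimates on the scattering subspace when
$d\ge 5$ and $\rho>6$, with an additional hypothesis if $d<8$. For Markovian potentials, unitarity of the wave
operators was first proved by Pillet \cite{Pil}, for well localized potentials, by means of an operator-valued
Feynman--Kac formula. Cheremshantsev \cite{Cher} treated a potential carried by a Brownian particle in $\R^3$.
Beceanu and Soffer \cite{BeSo} proved averaged Strichartz estimates for $d\ge 3$ and rapidly mixing reversible
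processes; in the scale \eqref{eqshort} their assumptions require at least $\rho>2$. For general time
dependence each of the two ranges in \eqref{eqcompl} has a dynamical description, see \cite{KiYa}, \cite{YoKa}
and the review \cite{Sof}, but these descriptions do not relate one range to the other.

Our proofs use several classical tools. For completeness these are Rosenblum's lemma \cite{Ros}, to which we add
an averaging over $\om$, and the multipliers of Morawetz \cite{Mor}, used on all scales as in \cite{PeVe}.
For the counterexamples they are Gaussian wave packets \cite{Hel}, \cite{Hag} and the Ermakov--Lewis invariant
\cite{Lew}. The idea of keeping a particle in a slowly spreading bound state is Yafaev's \cite{Yaf}.
The task here is to arrange infinitely many such states into a recurrent short-range pattern.

Sections \ref{secstat} and \ref{secfreq} contain the preparatory estimates. Completeness is proved in
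Section \ref{seccompl} and applied to Markov processes in Section \ref{secMarkov}. Section \ref{sectraps} gives a
criterion for capture, from which the two counterexamples are derived in Sections \ref{secqp} and \ref{secsharp}.
Section \ref{secexam} lists some concrete models.

\section{Preliminaries: wave operators of stationary potentials}
\label{secstat}

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and the scalar product in $L^2(\R^d)$.
Let $\DC$ be the dense subspace of functions whose Fourier transforms belong to $C_c^{\infty}(\R^d\setminus\{0\})$.

The propagator $U_{\om}(t,s)$ of a short-range potential \eqref{eqstat} is given by the norm convergent Dyson series.
So it is strongly measurable and satisfies $U_{\om}(t+r,s+r)=U_{\theta_r\om}(t,s)$. For $\phi\in\DC$
one has $\|\jp{x}^{-\rho}e^{-itH_0}\phi\|=O(|t|^{-\rho})$. By Cook's argument the limits \eqref{eqwave} exist for
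every $\om$, and
\begin{equation}
\label{eqcov}
U_{\om}(t,0)W_{\pm}(\om)=W_{\pm}(\theta_t\om)e^{-itH_0}.
\end{equation}

Stationarity enters the proof of completeness only through the following bound on the mean time spent in a given state.

\begin{prop}
\label{propRos}
Let $\phi\in\DC$ and $\psi(t)=U_{\om}(t,0)W_{\pm}(\om)\phi$, with either sign. Then
\begin{equation}
\label{eqRos}
\E\int_{\R}\|K\psi(t)\|^2\,dt\le C_{\phi}\|K\|_{HS}^2
\end{equation}
for any non-random Hilbert--Schmidt operator $K$.
\end{prop}

\begin{proof}
The spectral measure of $\phi$ for $H_0$ has a bounded density. Hence the Plancherel and Cauchy--Schwarz
inequalities in the spectral representation give Rosenblum's bound
\[
\int_{\R}|(g,e^{-itH_0}\phi)|^2\,dt\le C_{\phi}\|g\|^2, \qquad g\in L^2(\R^d).
\]
By \eqref{eqcov} and the invariance of $\P$, for each $t$,
\[
\E|(g,\psi(t))|^2=\E|(W_{\pm}^*(\theta_t\om)g,e^{-itH_0}\phi)|^2=\E|(W_{\pm}^*(\om)g,e^{-itH_0}\phi)|^2 .
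\]
Since $\|W_{\pm}^*g\|\le\|g\|$, the integral of this function over $t$ is at most $C_{\phi}\|g\|^2$.
It remains to sum over $g=K^*g_n$, where $\{g_n\}$ is an orthonormal basis.
\end{proof}

\section{Preliminaries: commutators localized in momentum}
\label{secfreq}

The estimates of this section are deterministic. The letters $k,l$ run over $2^{\Z}$. Choose a smooth
$\chi\ge 0$ supported in $\{1/2<|p|<2\}$ such that the operators $\chi_k=\chi(p/k)$ sum to the identity. Put
\[
\tilde\chi_k=\sum_{k/4\le l\le 4k}\chi_l .
\]
The symbol of $\tilde\chi_k$ equals one for $k/4\le|p|\le 4k$.

Let $\QC_k$ be the set of integral operators whose kernels satisfy
\[
|Q(x,y)|\le k^d\jp{k(x-y)}^{-d-4}.
\]
Up to constant factors independent of $k$, this set contains $m(p/k)$ for any fixed $m\in C_c^{\infty}$, is closed
under products, and is contained in $\QC_l$ for $k/4\le l\le 4k$. Let $\al_R(x)=\jp{x/R}^{-3/2}$. Direct integration
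and the Schur test show that, for $Q\in\QC_k$,
\begin{equation}
\label{eqQ}
\|Q\|\le C, \qquad \|wQ\|_{HS}^2\le Ck^d\int|w(x)|^2dx, \qquad \|\al_RQf\|\le C\|\al_Rf\| \ \text{ if } kR\ge 1.
\end{equation}
By a {\it $k$-observable} we mean a self-adjoint operator $B\in C_0\QC_k$ whose range consists of functions with
Fourier support in $\{k/2\le|p|\le 2k\}$. Here $C_0$ is a sufficiently large constant depending on $d$ and $\chi$.
In particular, $\chi_k$ is a $k$-observable.

\begin{prop}
\label{propMor}
There are constants $c>0$ and $L_0\ge 1$ such that the following holds.

(i) For any $k$ and $R\ge L_0/k$ there is a $k$-observable $B$ with
\begin{equation}
\label{eqMor}
(f,i[H_0,B]f)\ge c\,\frac{k}{R}\,\|\al_R\chi_kf\|^2, \qquad f\in L^2(\R^d).
\end{equation}

(ii) For any $k$ and $s>1$,
\begin{equation}
\label{eqsmooth}
\int_{\R}\|\jp{x}^{-s/2}\chi_ke^{-itH_0}f\|^2dt\le C_{k,s}\|f\|^2 .
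\end{equation}
\end{prop}

\begin{proof}
(i) Let $h=(R^2+|x|^2)^{1/2}$ and
\[
B=\frac{1}{2k}\,\chi_k(\nabla h\cdot p+p\cdot\nabla h)\chi_k .
\]
This is a $k$-observable, because $|\nabla h|\le 1$. One has
\[
i[H_0,B]=k^{-1}\chi_k\bigl(p\cdot h''p-\tfrac14\Delta^2h\bigr)\chi_k,
\qquad h''\ge R^{-1}\al_R^2, \qquad |\Delta^2h|\le CR^{-3}\al_R^2 .
\]
We can write $\chi_k=k^{-1}\sum_jm_j(p/k)p_j\chi_k$ with $m_j\in C_c^{\infty}$. So \eqref{eqQ} gives
$k\|\al_R\chi_kf\|\le C\|\al_R\nabla\chi_kf\|$. The left side of \eqref{eqMor} is therefore at least
\[
(k/R)\,(C^{-1}-C(kR)^{-2})\,\|\al_R\chi_kf\|^2 ,
\]
which proves (i) for large $L_0$.

(ii) Integrating \eqref{eqMor} along the free evolution gives
\[
\int\|\al_R\chi_ke^{-itH_0}f\|^2dt\le C(R/k)\|f\|^2 .
\]
Multiply by $R^{-s}$ and sum over dyadic $R\ge L_0/k$.
\end{proof}

Next we estimate the commutator with a real potential $V=V_1+V_2$ such that
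\begin{equation}
\label{eqV12}
|V_1|+\jp{x}|\nabla V_1|\le C\jp{x}^{-\rho}, \qquad |V_2|\le C\jp{x}^{-\si}.
\end{equation}
Put $w_1=\jp{x}^{-(1+\rho)/2}$, $w_2=\jp{x}^{-\si/2}$ and
\[
N_k(f)=k^{-1/2}\|w_1f\|+\|w_2f\| .
\]
For $d=1$ we shall only need the case $V_1=0$, and we then set $w_1=0$.

\begin{prop}
\label{propcomm}
Let \eqref{eqV12} hold, with $1<\rho<2$ if $d\ge 2$ and with $V_1=0$ if $d=1$. Then, for any $k$-observable $B$,
\begin{equation}
\label{eqcomm}
|(f,[V,B]f)|\le C\bigl(N_k(Bf)+N_k(\tilde\chi_kf)\bigr)\sum_lN_l(\chi_lf),
\end{equation}
with $C$ independent of $k$, $B$ and $f$.
\end{prop}

\begin{proof}
The contribution of $V_2$ is at most $C\|w_2Bf\|\,\|w_2f\|$, which is bounded by the right side of \eqref{eqcomm}.

To treat $V_1$, take a real even Schwartz function $\zeta$ with integral one and Fourier support in
$\{|p|\le 1/8\}$. Let $V^{<k}$ be the convolution of $V_1$ with $k^d\zeta(kx)$, and let $V^{>k}=V_1-V^{<k}$. We claim that
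\begin{equation}
\label{eqsplit}
|V^{>k}(x)|\le Ck^{-1}\jp{x}^{-1-\rho}, \qquad |\nabla V^{<k}(x)|\le C(k^{-1}+\jp{x})^{-1-\rho}.
\end{equation}
Indeed, considering separately $|z|\le\jp{x}/2$ and $|z|>\jp{x}/2$ we see that
\[
|V_1(x)-V_1(x-z)|\le C\frac{|z|}{\jp{x}}\bigl(\jp{x}^{-\rho}+\jp{x-z}^{-\rho}\bigr).
\]
Since $\rho<d$, the Hardy--Littlewood maximal function of $\jp{x}^{-\rho}$ is bounded by $C\jp{x}^{-\rho}$.
Integrating the last inequality against $k^d|\zeta(kz)|$ gives the first bound in \eqref{eqsplit}.
Integrating it against $k^{d+1}|(\nabla\zeta)(kz)|$ gives $|\nabla V^{<k}|\le C\jp{x}^{-1-\rho}$, because
$\nabla\zeta$ has integral zero. Finally, $|V_1(x)|\le C|x|^{-\rho}$ and scaling give $|\nabla V^{<k}|\le Ck^{1+\rho}$.
This proves \eqref{eqsplit}.

If $z$ lies on the segment $[x,y]$, then both $k^{-1}+\jp{x}$ and $k^{-1}+\jp{y}$ are at most
$(k^{-1}+\jp{z})(1+k|x-y|)$. Hence
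\[
|V^{<k}(x)-V^{<k}(y)|\le Ck^{-1}\jp{k(x-y)}^{2+\rho}w_1(x)w_1(y).
\]
By the Fourier supports, $[V^{<k},B]=\tilde\chi_k[V^{<k},B]\tilde\chi_k$. Since $\rho<2$, the Schur test yields
\[
|(f,[V^{<k},B]f)|\le Ck^{-1}\|w_1\tilde\chi_kf\|^2\le CN_k(\tilde\chi_kf)\sum_lN_l(\chi_lf).
\]

For the remaining part,
\[
|(f,[V^{>k},B]f)|\le 2\sum_l|(\chi_lf,V^{>k}Bf)| .
\]
If $l\ge 8k$, we can replace $V^{>k}$ by $V^{>l}$ in the $l$th term, because $(V^{<l}-V^{<k})Bf$ has Fourier support
in $\{|p|\le 3l/8\}$. So by \eqref{eqsplit} the $l$th term, for any $l$, is at most
\[
C\max(k,l)^{-1}\|w_1\chi_lf\|\,\|w_1Bf\|\le CN_l(\chi_lf)N_k(Bf). \qedhere
\]
\end{proof}

\section{Completeness: general stationary potentials}
\label{seccompl}

We now combine the two sources of decay. A component of small momentum $k$ is controlled by Proposition
\ref{propRos} inside the ball of radius about $k^{-(d+1)/(d-1)}$, and by Proposition \ref{propMor} outside it.

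\begin{theorem}
\label{thcompl}
Let $d\ge 1$ and let $V=V_1+V_2$ be a stationary potential satisfying \eqref{eqV12}, uniformly in $t$ and $\om$, with
\[
\rho>\max\Bigl(1,\frac{2(d-1)}{d+1}\Bigr), \qquad \si>\frac{2d}{d+1}.
\]

(i) For any $\phi\in\DC$,
\[
\E\int_{\R}\|\jp{x}^{-\si/2}U_{\om}(t,0)W_{\pm}(\om)\phi\|^2\,dt<\infty .
\]

(ii) $\Ran W_+(\om)=\Ran W_-(\om)$ for almost all $\om$.
\end{theorem}

\begin{proof}
Decreasing the exponents, we can assume that $\rho,\si<2$. For $d=1$ we include $V_1$ in $V_2$, decreasing $\si$
again if necessary. Fix $\phi\in\DC$ and one of the signs, and put
\[
\psi(t)=U_{\om}(t,0)W_{\pm}(\om)\phi, \qquad \psi_k=\chi_k\psi .
\]

(i) For $T>0$ let $\|f\|_T^2=\E\int_{-T}^T\|f(t)\|^2dt$, and define
\[
X^2=\sup_k\sup_{R\ge L_0/k}\frac{k}{R}\|\al_R\psi_k\|_T^2,
\]
\[
y_k=\sup_{Q\in\QC_k}\bigl(k^{-1/2}\|w_1Q\psi_k\|_T+\|w_2Q\psi_k\|_T\bigr), \qquad Y=\sum_ky_k .
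\]
Here $Q$ does not depend on $t$ or $\om$. The constants below may depend on $\phi$, but not on $T$.

For a $k$-observable $B$ the function $(\psi,B\psi)$ is bounded by $C$ and is absolutely continuous, with
derivative $(\psi,i[H_0+V,B]\psi)$. There are no domain problems, as $B=\tilde\chi_kB\tilde\chi_k$. Taking $B$ from
Proposition \ref{propMor} we get
\begin{equation}
\label{eqHeis}
\frac{k}{R}\|\al_R\psi_k\|_T^2\le C+C\,\E\int_{-T}^T|(\psi,[V,B]\psi)|\,dt .
\end{equation}
In particular, $X^2\le C(1+T)$ is finite. Next, $B\psi$ and $\tilde\chi_k\psi$ are the sums of $B\psi_l$ and of
$\psi_l=\tilde\chi_l\psi_l$, respectively, over $k/4\le l\le 4k$. So \eqref{eqcomm} and the Cauchy--Schwarz and Minkowski inequalities give,
for every $k$-observable,
\begin{equation}
\label{eqcommY}
\E\int_{-T}^T|(\psi,[V,B]\psi)|\,dt\le CY\sum_{k/4\le l\le 4k}y_l .
\end{equation}
Together with \eqref{eqHeis} this implies
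\begin{equation}
\label{eqXY}
X\le C(1+Y).
\end{equation}

We claim that, conversely, for any $L\ge L_0$,
\begin{equation}
\label{eqYX}
Y\le C_L+CL^{-\de}X,
\end{equation}
where $C$ and $\de>0$ do not depend on $L$. Let $s>1$, $Q\in\QC_k$ and $R\ge\max(1,L_0/k)$.
On the ball $\{|x|\le R\}$ we apply \eqref{eqRos} and the second bound in \eqref{eqQ}. On the annuli
$\{2^nR<|x|\le 2^{n+1}R\}$ we apply the third bound in \eqref{eqQ} and the definition of $X$. The result is
\begin{equation}
\label{eqkey}
\|\jp{x}^{-s/2}Q\psi_k\|_T^2\le Ck^d\int_{|x|\le R}\jp{x}^{-s}dx+Ck^{-1}R^{1-s}X^2 .
\end{equation}
We use this with $s=1+\rho$ and $s=\si$.

Let first $k\le 1$ and $d\ge 2$. Put $q=(d+1)/(d-1)$ and $R=Lk^{-q}$. The assumptions on $\rho$ and $\si$ imply that
\[
\de_1=q\rho-2>0, \qquad \de_2=q(\si-1)-1>0 .
\]
The integral in \eqref{eqkey} is at most $C_L(1+|\ln k|)(1+k^{-q(d-s)})$. Since $q(d-1)=d+1$, we obtain
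\[
\begin{aligned}
k^{-1}\|w_1Q\psi_k\|_T^2&\le C_L(1+|\ln k|)(k^{d-1}+k^{\de_1})+CL^{-\rho}k^{\de_1}X^2,\\
\|w_2Q\psi_k\|_T^2&\le C_L(1+|\ln k|)(k^{d}+k^{\de_2})+CL^{1-\si}k^{\de_2}X^2 .
\end{aligned}
\]
For $d=1$ only the second line is needed. It holds with any $q\ge 1$ such that $\de_2>0$, because the
integral in \eqref{eqkey} is then bounded.

For $1<k\le L$ we take $R=L$ and get $y_k\le C_L+Ck^{-1/2}L^{(1-\si)/2}X$. For $k>L$ all radii $R\ge 1$
are allowed in the definition of $X$, so that
\[
\|\jp{x}^{-s/2}Q\psi_k\|_T^2\le C\sum_{n\ge 0}2^{-ns}\|\al_{2^n}\psi_k\|_T^2\le CX^2/k,
\]
and $y_k\le Ck^{-1/2}X$. Summation over the three ranges of $k$ proves \eqref{eqYX}.

Choosing $L$ large, we conclude from \eqref{eqXY}, \eqref{eqYX} and the finiteness of $X$ that $X$ and $Y$ are bounded
uniformly in $T$. Since $\|w_2\psi\|_T\le CY$, this proves (i).

(ii) Let us show that $e^{itH_0}\psi(t)$ almost surely converges in norm both as $t\to+\infty$ and as $t\to-\infty$.
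For a fixed $k$,
\[
\frac{d}{dt}e^{itH_0}\psi_k=-ie^{itH_0}\chi_kf, \qquad f=V^{<k}\tilde\chi_k\psi+V^{>k}\psi+V_2\psi .
\]
Let $s=\min(\rho,\si)>1$. By \eqref{eqsplit}, the bound $|V^{<k}|\le C\jp{x}^{-\rho}$ and the inequality $w_1\le w_2$,
\[
\|\jp{x}^{s/2}f\|\le C_k\bigl(\|\jp{x}^{-\rho/2}\tilde\chi_k\psi\|+\|w_2\psi\|\bigr).
\]
By \eqref{eqkey} and (i), the right side almost surely belongs to $L^2(\R,dt)$. The estimate dual to \eqref{eqsmooth} is
\[
\Bigl\|\int_{t_1}^{t_2}e^{itH_0}\chi_kf\,dt\Bigr\|^2\le C_{k,s}\int_{t_1}^{t_2}\|\jp{x}^{s/2}f\|^2dt .
\]
Hence each $e^{itH_0}\psi_k(t)$ has norm limits at $\pm\infty$.

It remains to exclude a loss of mass to $k=0$ or $k=\infty$. Since $\chi_k$ commutes with $H_0$, we have
\[
\sup_{t\in\R}(\psi(t),\chi_k\psi(t))\le(\psi(0),\chi_k\psi(0))+\int_{\R}|(\psi,[V,\chi_k]\psi)|\,dt .
\]
Summing \eqref{eqcommY} with $B=\chi_k$ over $k$ and letting $T\to\infty$, we find that
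\[
\E\sum_k\sup_{t\in\R}(\psi(t),\chi_k\psi(t))<\infty .
\]
For a finite set $F$ of indices, $\|\psi-\sum_{k\in F}\psi_k\|^2\le\sum_{k\notin F}(\psi,\chi_k\psi)$. Thus the series
$\sum_k\psi_k(t)$ almost surely converges uniformly in $t$, and $e^{itH_0}\psi(t)$ has both limits.

Consequently $W_{\pm}\phi\in\Ran W_+\cap\Ran W_-$ almost surely. Let $\phi$ run over a countable dense subset
of $\DC$. Since the ranges are closed, they coincide.
\end{proof}

\section{Completeness: Markovian potentials}
\label{secMarkov}

The space $\Ran W_+$ is determined by the future of the potential, and $\Ran W_-$ by its past.
For a Markov process their equality is therefore very restrictive.

Let $\xi_t=\xi_0\circ\theta_t$ be a stationary Markov process with one-dimensional distribution $\mu$ and
transition operators $T_t$ in $L^2(\mu)$. We impose the following condition, which excludes deterministic flows.

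\medskip
\noindent (M) If $g$ is real, bounded and measurable, and $\E|g(\xi_t)-g(\xi_0)|^2=O(t^2)$ as $t\to 0$, then $g$ is
constant $\mu$-almost everywhere.
\medskip

The expectation in (M) equals $2(g,(1-T_t)g)_{L^2(\mu)}$. Hence (M) holds if $\|T_tg\|\le e^{-ct}\|g\|$ for
functions of mean zero, with some $c>0$. It also holds for every ergodic reversible process, with or without a spectral gap,
because $(g,(1-T_t)g)/t$ is then nonincreasing in $t$. For an irreducible chain with finitely many states it is obvious.

We need three standard facts on a static operator $H=H_0+u$ with a real short-range $u$.

(a) The orthogonal complement to the range of its wave operator is the closed span of its eigenfunctions \cite{Agmon}.

(b) It has no positive eigenvalues (Kato's theorem, see Theorem XIII.58 of \cite{RS}).

(c) An $H^2$ solution of $Hf=\la f$ that vanishes on a set of positive measure is zero \cite{FiGo}.

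\begin{theorem}
\label{thMarkov}
Let $\xi_t$ satisfy (M), and let $V(t,x)=u(\xi_t,x)$ satisfy the assumptions of Theorem \ref{thcompl}.
Suppose that the map $\xi\mapsto u(\xi,\cdot)\in L^{\infty}(\R^d)$ is not constant $\mu$-almost everywhere.
Then $W_+$ and $W_-$ are almost surely unitary. Thus, with probability one, every $L^2$ solution of \eqref{eqSch}
is asymptotically free.
\end{theorem}

\begin{proof}
Let $P(\om)=1-W_+W_+^*$. By Theorem \ref{thcompl}, $P=1-W_-W_-^*$ almost surely. So, up to null sets, the
random variable $(f,Pf)$ is measurable with respect to both the future $\{\xi_t\}_{t\ge 0}$ and the past
$\{\xi_t\}_{t\le 0}$. By the Markov property it has the form $g(\xi_0)$. By \eqref{eqcov},
\begin{equation}
\label{eqcovP}
P(\theta_t\om)=U_{\om}(t,0)P(\om)U_{\om}(0,t).
\end{equation}
For $f\in H^2$ we have $\|U_{\om}(0,t)f-f\|\le C_f|t|$, and so $|g(\xi_t)-g(\xi_0)|\le C_f|t|$.
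By (M), $g$ is constant. Taking $f$ from a countable dense set, we see that $P$ is almost surely equal to a
non-random projection, which we again denote by $P$.

By \eqref{eqcovP} and continuity in $t$, almost surely
\[
(U_{\om}(0,t)f,PU_{\om}(0,t)f')=(f,Pf')
\]
for all $t$. Let $H(\xi)=H_0+u(\xi,\cdot)$. Differentiating, for $f,f'$ from a countable dense subset of $H^2$, we get
$(H(\xi_t)f,Pf')=(f,PH(\xi_t)f')$ for almost all $t$. By Fubini's theorem, $P$ preserves $H^2$ and commutes with
$H(\xi)$ for $\mu$-almost all $\xi$. Choose two such points $\xi,\xi'$ with different potentials and put
$H=H(\xi)$. Then $P$ commutes with the multiplication by $u(\xi,\cdot)-u(\xi',\cdot)$. Hence it commutes with the
indicator $\1_A$ of the set
\[
A=\{x:|u(\xi,x)-u(\xi',x)|>\ep\}.
\]
This set is bounded and, for small $\ep>0$, has positive measure.

Since $P$ commutes with $U_{\om}$ and $PW_+=0$, we have $Pe^{-itH_0}\to 0$ strongly as $t\to+\infty$.
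Therefore $P$ annihilates the range of the wave operator of $H$. By (a) and (b), $H$ is bounded on $\Ran P$,
so that $\Ran P\subset H^2$. Moreover, $\Ran P$ is spanned by eigenfunctions of $H$.

Let $f\in\Ran P$ and $Hf=\la f$. Then $f_1=\1_Af$ and $f_2=f-f_1$ belong to $\Ran P\subset H^2$. The second
derivatives of an $H^2$ function vanish almost everywhere on its zero set. Applying this to $f_1$ and $f_2$ we get
$\Delta f_1=\1_A\Delta f$. Thus $Hf_j=\la f_j$ for $j=1,2$, and both functions vanish by (c). Hence $P=0$.
\end{proof}

\section{Gaussian packets and moving traps}
\label{sectraps}

We turn to the counterexamples. The next statement reduces capture to a question about one classical trajectory $z(t)$.

\begin{prop}
\label{propcapture}
Let $d\ge 3$ and let $V$ be a continuous short-range potential. Let $z:\R\to\R^d$ and $\ka:\R\to\R$ be smooth, with
$\ddot z$ and $\ka$ bounded, and let $a$ be a complex solution of
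\begin{equation}
\label{eqlin}
\ddot a=-\ka a
\end{equation}
with $\operatorname{Im}(\bar a\dot a)=1$. Suppose that $V$ coincides with the polynomial
\[
\Pi(t,x)=V(t,z(t))-\ddot z(t)\cdot(x-z(t))+\tfrac12\ka(t)|x-z(t)|^2
\]
for $|x-z(t)|\le\ell(t)$. Suppose also that, with positive constants $c,C,\de$,

(i) for $t\le-1$, $\Pi(t,\cdot)=0$ and $\ell(t)\ge c|t|$;

(ii) for $t\ge-1$, $|a(t)|\le C\jp{t}^{-\de}\min(\ell(t),\jp{t})$.

\noindent Then the wave operators of $V_{\la}(t,x)=\la^2V(t,x/\la)$ satisfy
$\Ran W_-\not\subset\Ran W_+$ for all $\la\ge\la_0$. The number $\la_0$ depends only on $d$, the constants in the assumptions,
and the values $a(-1)$, $\dot a(-1)$.
\end{prop}

\begin{proof}
Let $y=x-\la z(t)$, and let $S$ be a primitive of $|\dot z|^2/2-V(t,z)$. Direct substitution shows that the function
\[
\varphi(t,x)=\pi^{-d/4}a^{-d/2}\exp\Bigl\{\frac{i\dot a}{2a}|y|^2+i\la\dot z\cdot y+i\la^2S\Bigr\},
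\]
with a continuous branch of the power, solves the Schr\"odinger equation with the potential
$\Pi_{\la}=\la^2\Pi(t,x/\la)$. As $\operatorname{Im}(\dot a/a)=|a|^{-2}$, we have
$|\varphi|^2=\pi^{-d/2}|a|^{-d}e^{-|y|^2/|a|^2}$ and $\|\varphi\|=1$.
The difference $V_{\la}-\Pi_{\la}$ vanishes for $|y|\le\la\ell$, and elsewhere
\[
|\varphi|\le e^{-\la^2\ell^2/(4|a|^2)}\tilde\varphi, \qquad \tilde\varphi=|a|^{-d/2}e^{-|y|^2/(4|a|^2)}.
\]

Let $\la\ge 1$. For $t\ge-1$ we use $|V_{\la}-\Pi_{\la}|\le C(\la^2+|y|^2)$ and (ii) to get
\[
\|(V_{\la}-\Pi_{\la})\varphi\|\le C(\la^2+\jp{t}^2)\exp\{-c\la^2\jp{t}^{2\de}\}.
\]
For $t\le-1$ the function $a$ is affine, nonconstant and nonvanishing, so that $|a|$ is comparable with $|t|$.
Choose $1<s<\min(\rho,3/2)$. Since $2s<d$, we have $\||x|^{-s}\tilde\varphi\|\le C|a|^{-s}$ wherever the centre of
$\tilde\varphi$ lies. As $|V_{\la}|\le C\la^{2+s}|x|^{-s}$, condition (i) gives
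\[
\|(V_{\la}-\Pi_{\la})\varphi\|\le C\la^{2+s}e^{-c\la^2}|t|^{-s}.
\]
Thus $\int_{\R}\|(V_{\la}-\Pi_{\la})\varphi\|\,dt$ is finite and tends to zero as $\la\to\infty$.
Let $U$ be the propagator of $V_{\la}$. By Duhamel's formula the unit vectors
$\psi_{\pm}=\lim_{t\to\pm\infty}U(0,t)\varphi(t)$ exist, and $\|\psi_+-\psi_-\|<1$ for $\la\ge\la_0$.

For $t\le-1$ the function $\varphi$ is a free solution, so that $\psi_-\in\Ran W_-$. On the other hand, for
$\phi\in\DC$ the free dispersive estimate and (ii) give
\[
|(e^{-itH_0}\phi,\varphi(t))|\le Ct^{-d/2}\|\varphi(t)\|_{L^1}\le C(|a(t)|/t)^{d/2}\to 0, \qquad t\to+\infty .
\]
Hence $\psi_+$ is orthogonal to $\Ran W_+$. Since it is not orthogonal to $\psi_-$, we have $\psi_-\notin\Ran W_+$.
\end{proof}

Our potentials will be assembled from the following blocks. Fix $\eta\in C_c^{\infty}(\R^d)$ that equals one for
$|x|\le 2$ and vanishes for $|x|\ge 3$. A {\it trap} with centre $Z(t)$, width $b(t)>0$ and radius $r(t)>0$ is the potential
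\begin{equation}
\label{eqtrap}
\Bigl(-\ddot Z\cdot(x-Z)+\frac{\ka}{2}|x-Z|^2\Bigr)\,\eta\Bigl(\frac{x-Z}{r}\Bigr),
\qquad \ka=\frac{1}{b^4}-\frac{\ddot b}{b}.
\end{equation}
We call traps {\it disjoint} if, at each time, their balls $\{|x-Z|\le 3r\}$ are disjoint. The potential \eqref{eqtrap}
vanishes identically on any time interval where $Z$ is affine and
\begin{equation}
\label{eqfreewidth}
b(t)^2=b_0^2+(t-t_0)^2/b_0^2
\end{equation}
with some $b_0>0$ and $t_0$. This allows one to switch traps on and off smoothly.

Consider a classical particle in the trap. While its deviation $y$ from the centre is less than $2r$, it satisfies
$\ddot y=-\ka y$. On the real or complex solutions of this equation the Ermakov--Lewis invariant
\begin{equation}
\label{eqErm}
I(y)=\bigl(|y|^2/b^2+|b\dot y-\dot by|^2\bigr)^{1/2}
\end{equation}
is constant. Indeed, the functions $y_1=y/b$ and $y_2=b\dot y-\dot by$ satisfy $\dot y_1=y_2/b^2$ and
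$\dot y_2=-y_1/b^2$. At a fixed time $I$ is a norm on the pairs $(y,\dot y)$.

\section{Capture: quasi-periodic potentials}
\label{secqp}

In the first construction a trap is launched at each integer time. The traps slow down and widen as they move away,
and their directions are spread evenly enough to keep them apart.

\begin{theorem}
\label{thqp}
Let $d\ge 3$ and $1<\rho<(4d-2)/(2d+3)$. There exist a vector $\bar\nu\in\R^d$ with rationally independent
components and a real function $v\in C^{\infty}(\R^d/\Z^d\times\R^d)$ with $|v(\om,x)|\le C\jp{x}^{-\rho}$, such that
\[
\Ran W_-(\om)\not\subset\Ran W_+(\om)
\]
for the potential $v(\om+t\bar\nu,x)$ and every $\om\in\R^d/\Z^d$.
\end{theorem}

\begin{proof}
Let $\nu=(2^{1/d},\dots,2^{(d-1)/d})$ and $\bar\nu=(1,\nu)$. The components of $\bar\nu$ form a basis of a real number field.
Therefore $\nu$ is badly approximable (see Chapter II of \cite{Schm}):
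\begin{equation}
\label{eqbad}
\operatorname{dist}(j\nu,\Z^{d-1})\ge cj^{-1/(d-1)}, \qquad j=1,2,\dots
\end{equation}
Put
\[
\ga=\frac{2d+3}{4d}<1, \qquad \be=\ga-\frac1d=\frac{2d-1}{4d}<\frac12 .
\]
Then $\ga-2+\be=-2\be$ and $\rho<2\be/\ga$. Fix $\de>0$ such that $\ga\rho\le 2\be-4\de$.

Choose a smooth function $\Ga$ with $\dot\Ga>0$, such that $\Ga(s)=s$ for $s\le 1$ and $\dot\Ga(s)=s^{\ga-1}$ for
$s\ge 2$. Choose a smooth $b>0$ with $b(s)=\jp{s}$ for $s\le 1$ and $b(s)=s^{\be-\de}$ for $s\ge 2$.
Let $f\in C_c^{\infty}((0,1)^{d-1})$ be real and equal to one on a nonempty open set. For $\vartheta\in[0,1)^{d-1}$ let
$F(s,\vartheta,x)$ be $f(\vartheta)$ times the trap with centre $\Ga(s)(1,\vartheta)$, width $b(s)$ and radius
$r(s)=\ep\jp{s}^{\be}$. We call $s$ the age of the trap. Extend $F$ periodically in $\vartheta$. This gives a smooth function.

By \eqref{eqfreewidth}, $F=0$ for $s\le 1$. If $\ep$ is small, then on the support of $F$ we have $x_1\ge\Ga(s)/2\ge 1/2$,
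and $|x|$ is comparable with $s^{\ga}$. Since $|\ddot\Ga|\le Cs^{\ga-2}$ and $|\ka|\le Cs^{-4\be+4\de}$ there,
\begin{equation}
\label{eqFbound}
|F|\le C(s^{\ga-2+\be}+s^{-2\be+4\de})\le C\jp{x}^{-\rho}.
\end{equation}
For $\om=(\tau,\vartheta)$ define
\[
v(\om,x)=\sum_{n\in\Z}F(\tau-n,\,\vartheta-(\tau-n)\nu,\,x).
\]
The sum is locally finite, so that $v$ is smooth, and it is $\Z^d$-periodic in $\om$. The potential $v(\om+t\bar\nu,x)$
consists of traps indexed by $n$. The $n$th trap has age $t+\tau-n$ and a fixed direction $(1,\vartheta_n)$, where
$\vartheta_n$ is the fractional part of $\vartheta+(n-\tau)\nu$.

Let us check that the traps of non-negative age are disjoint. Take two of them, with ages $s\ge 0$ and $s'=s+j$, $j\ge 1$,
and with directions $(1,\vartheta)$ and $(1,\vartheta')$. Then
\[
\Ga(s')|\vartheta'-\vartheta|\le|\Ga(s')\vartheta'-\Ga(s)\vartheta|+|\vartheta|(\Ga(s')-\Ga(s)).
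\]
So by \eqref{eqbad} the distance between the centres is at least
\[
c\bigl(\Ga(s')-\Ga(s)+\Ga(s')|\vartheta'-\vartheta|\bigr)\ge c\,(s')^{\ga}\Bigl(\frac{j}{s'}+j^{-1/(d-1)}\Bigr)\ge c\,(s')^{\ga-1/d}.
\]
For the last step, use the first summand if $j\ge(s')^{(d-1)/d}$ and the second one otherwise. Since $\ga-1/d=\be$, the traps
are disjoint for small $\ep$. In particular, \eqref{eqFbound} implies $|v|\le C\jp{x}^{-\rho}$.

For any $\om$ the points $\vartheta_n$ are dense in the cube, so that $f(\vartheta_n)=1$ for some $n$. By \eqref{eqcov}
the assertion is invariant under shifts of time, and we can assume that this trap has age $t$. We apply Proposition
\ref{propcapture} with
\[
z(t)=\Ga(t)(1,\vartheta_n), \qquad a(t)=b(t)\exp\Bigl\{i\int_0^tb(s)^{-2}ds\Bigr\},
\]
and with $\ell(t)=r(t)$ for $t\ge 0$ and $\ell(t)=1/2+|t|$ for $t<0$. The function $a$ solves \eqref{eqlin} with the
required normalization, and $|a(t)|=t^{\be-\de}$ for $t\ge 2$. Thus all the assumptions hold, with constants
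independent of $\om$. The function $\la_0^2v(\om,x/\la_0)$ has the required properties.
\end{proof}

\section{Capture: regular potentials below the critical rate}
\label{secsharp}

The traps of the previous section are much smaller than their distance to the origin, so that they are not regular of order $\rho$.
For a regular potential the size and the distance have to be comparable, which leaves room for only boundedly many traps
on each scale. We therefore let each trap collect the contents of many smaller ones.

Recall that a function of time is {\it limit-periodic} if it is a uniform limit of continuous periodic functions.
Its hull is the uniform closure of the set of its translates.

\begin{theorem}
\label{thsharp}
Let $d\ge 4$ and $1<\rho<2(d-1)/(d+1)$. There exists a real smooth potential $V$, limit-periodic as a function
$\R\to L^{\infty}(\R^d)$, such that
\begin{equation}
\label{eqsymbol}
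|\partial_x^{\al}V(t,x)|\le C_{\al}\jp{x}^{-\rho-|\al|}
\end{equation}
for all multi-indices $\al$, and $\Ran W_-\not\subset\Ran W_+$ for every element of its hull.
\end{theorem}

\begin{proof}
{\it Parameters.} For an integer $m$ put
\[
M=m^d, \qquad \La=M^{2/(2+\rho)}, \qquad G=\frac{\La^2}{M}=m^{d(2-\rho)/(2+\rho)}, \qquad \mu=\frac{1}{25\sqrt d\,m}.
\]
Then $\La<M$ and $(\La/M)^2=\La^{-\rho}$. The inequality $\rho<\rho_d$ is equivalent to $d(2-\rho)>2+\rho$. So we can fix $m$ such that
\begin{equation}
\label{eqparam}
\La\ge 8, \qquad \mu\le 1/4, \qquad \mu G\ge 4 .
\end{equation}
A small number $\ep\le 1/\La$ will be chosen later.

Let $g_0,\dots,g_{M-1}$ be the points of the grid $(2\sqrt d\,m)^{-1}\{0,\dots,m-1\}^d$, and extend $g_j$ to $j\in\Z$
with period $M$. Note that $|g_j|<1/2$. Let $e_1,e_2$ be the first two coordinate vectors. Choose points $A^{\pm}$ within the distance
$1/2$ of $3e_1\pm 3e_2$. Put $A_j=A^++g_j$ if $\lfloor j/M\rfloor$ is even, and $A_j=A^-+g_j$ if it is odd.
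These $2M$ points lie in the strip $2\le x_1\le 4$. They form two clusters, in $\{x_2\ge 2\}$ and in $\{x_2\le-2\}$.
Taking $A^{\pm}$ outside a finite union of lines, we ensure that no two of them lie on the same ray from $e_1$.

{\it The traps of generation zero.} The $j$th trap, $j\in\Z$, is present during the time interval $(j,D_j)$, where
$D_j=M(\lfloor j/M\rfloor+2)$. Its centre $Z_j$ moves in three stages:

\noindent -- during $[j,j+1/3]$ it {\it departs} from $e_1$ to $A_j$;

\noindent -- it rests at $A_j$ until the time $D_j-1/3$;

\noindent -- during $[D_j-1/3,D_j]$ it {\it arrives} from $A_j$ at $\La(e_1+\ep g_j)$.

\noindent All motions are along segments. They use one fixed smooth monotone parametrization by an interval of length $1/3$,
which is constant near both ends.

The width $b_j$ is a smooth positive function independent of $\ep$. Near $t=j$ it is given by \eqref{eqfreewidth} with
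$t_0=j$ and $b_0=1$. Near $t=D_j$ it is given by \eqref{eqfreewidth} with $t_0=D_j$ and $b_0=\mu\La$. We also require that
$b_j\le 2\mu\La$ during the arrival, and that $b_{j+2M}(t+2M)=b_j(t)$. The radius is $\ep b_j$.

Each trap vanishes near the ends of its interval. So the sum $V_0$ of these traps is smooth and $2M$-periodic in time.
For small $\ep$ it is supported in $\{1/2\le x_1,\ |x|\le 2\La\}$.

{\it The potential.} For $n\ge 1$ put
\[
V_n(t,x)=\La^{-n\rho}V_0(t/M^n,x/\La^n).
\]
Since $\La^{-\rho}=(\La/M)^2$, this is again a sum of traps, which we call the traps of generation $n$. Their centres,
widths and radii are
\begin{equation}
\label{eqgenn}
Z=\La^nZ_j(t/M^n), \qquad b=M^{n/2}b_j(t/M^n), \qquad r=\ep G^{n/2}b .
\end{equation}
One more term is needed to stop an incoming particle at $e_1$. Let $\Ga$ be a smooth nondecreasing function with $\Ga(t)=1+3t$ for
$t\le-1/4$ and $\Ga(t)=1$ for $t\ge-1/8$. Put
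\[
V_{-1}(t,x)=-\sum_{j\in\Z}\ddot\Ga(t-j)\,(x_1-\Ga(t-j))\,\eta\Bigl(\frac{x-\Ga(t-j)e_1}{\ep}\Bigr),
\qquad V=\sum_{n\ge-1}V_n .
\]
By scaling, $V$ satisfies \eqref{eqsymbol}. It is the uniform limit of its periodic partial sums. For small $\ep$
it vanishes on $\{x_1\le 1/8\}$.

{\it Disjointness.} Consider first generation zero. The traps present at one time have distinct indices modulo $2M$,
and hence distinct points $A_j$. At most one trap departs at a time, and departures are never simultaneous with arrivals.
A departing centre does not pass through the other points $A_i$. The traps that arrive together form one whole cluster,
and their centres stay at a distance at least $1$ from the other cluster. So the distances between the centres are bounded
below independently of $\ep$, except for two traps that arrive together. For such a pair the distance is at least
\[
\ep\La|g_i-g_j|\ge\frac{\ep\La}{2\sqrt d\,m}>12\ep\mu\La,
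\]
while both radii are at most $2\ep\mu\La$. Thus, for small $\ep$, the traps of generation zero are disjoint.
By scaling, so are the traps of any one generation.

A centre of generation $n$ satisfies $\La^n\le x_1\le\frac32\La^{n+1}$. Moreover, $x_1\le 4\La^n$ unless it is arriving,
and $x_1\ge 2\La^n$ unless it is departing. The arrivals of generation $n$ and the departures of generation $n+1$ take place,
respectively, in
\[
M^{n+1}\Z+[-M^n/3,0) \qquad\text{and}\qquad M^{n+1}\Z+(0,M^{n+1}/3].
\]
These sets are disjoint. As $\La\ge 8$, it follows that centres of generations $n<n'$ are at least $\La^{n'}/2$ apart.
Their radii are at most $C\ep\La^{n'}$. Finally, $V_{-1}$ is supported in $\{x_1\le 1+3\ep\}$ and acts only for
$t\in\Z+[-1/4,-1/8]$, when all centres satisfy $x_1\ge 2$. We fix $\ep$ so small that all traps are disjoint from each
other and from the support of $V_{-1}$.

{\it The captured trajectory.} Let $z(t)=\Ga(t)e_1$ for $t\le 0$. For $t\le-1/3$ this point lies in $\{x_1\le 0\}$,
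away from the support of $V$. For $-1/3\le t\le 0$ only the term $j=0$ of $V_{-1}$ acts near it. Hence $z$ solves Newton's
equation $\ddot z=-\nabla V(t,z)$. We continue it by this equation to $t>0$. At $t=0$ the particle rests at $e_1$, where a trap of
generation zero appears.

For a trap of generation $n$ let $I_n=I/(\ep G^{n/2})$, with $I$ from \eqref{eqErm}. By \eqref{eqgenn},
\begin{equation}
\label{eqIn}
|y|\le rI_n(y).
\end{equation}
When a trap of generation $n$ and index $j$ disappears, a trap of generation $n+1$ appears at $\La^{n+1}e_1$. At this moment
both centres are at rest, they differ by $\ep\La^{n+1}g_j$, and both widths have zero derivative.
The new width is $M^{(n+1)/2}$, and the old one is $\mu G^{1/2}$ times the new one. Therefore, by \eqref{eqparam}, at this moment
\begin{equation}
\label{eqtransfer}
I_{n+1}(y)\le\max\Bigl(\mu,\frac{1}{\mu G}\Bigr)I_n(y)\le\frac14I_n(y)
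\end{equation}
for any pair $(y,\dot y)$. The value of $I_{n+1}$ on the pair $(\ep\La^{n+1}g_j,0)$ is $|g_j|<1/2$.

Suppose that the deviation of the particle from the centre of a trap of generation $n$ satisfies $I_n\le 1$ when this trap appears.
By disjointness, \eqref{eqIn} and the conservation of $I$, the particle stays within the distance $r$ of the centre as long as
the trap is present. Its deviation from the centre of the next trap then satisfies $I_{n+1}\le 1/4+1/2$. By induction,
the particle passes through one trap of each generation.

We can now check the assumptions of Proposition \ref{propcapture}. For $t>0$ let $\ka(t)$ and $\ell(t)=r(t)$ be those of the
current trap. For $t\le 0$ let $\ka=0$, with $\ell=\ep$ on $(-1,0]$ and $\ell=|t|$ for $t\le-1$. Then $\ka$ is smooth,
$\ka$ and $\ddot z$ are bounded, $V=\Pi$ for $|x-z|\le\ell$, and (i) holds. Let $a$ solve \eqref{eqlin} with $a(t)=1+it$ for $t\le 0$.
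By \eqref{eqIn}, \eqref{eqtransfer} and the conservation of $I$, we have $|a|\le C4^{-n}r$ while the particle is in generation $n$.
During this period $\jp{t}$ is comparable with $M^n$, and $r\le C\La^n\le C\jp{t}$. This gives (ii) with $\de=\ln 4/\ln M$.

Finally, by a diagonal argument, any element of the hull has the form $\sum_nV_n(t+s_n,x)$, where each partial sum is a
translate of the corresponding partial sum of $V$. Each statement above on disjointness or on the passage between traps involves
only two generations. So these statements remain valid for the hull, with the same constants. After a shift of time we can assume that
$s_{-1}$ is an integer, and the same construction of $z$ applies. Thus $\la_0^2V(t,x/\la_0)$ is the required potential.
\end{proof}

Since $\rho_d\le 1$ exactly for $d\le 3$, Theorems \ref{thcompl} and \ref{thsharp} imply the following.

\begin{corollary}
The wave operators are almost surely complete for all stationary regular short-range potentials in $\R^d$ if and only if $d\le 3$.
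\end{corollary}

\begin{remark}
For $d\ge 3$ the exceptional null set in Theorem \ref{thcompl} cannot be removed, even for almost periodic potentials. In the last
construction keep only the traps with $j\equiv 2$ modulo $2M$. As $D_2=2M$, the trap of generation $n$ with index $2$ disappears
just when the trap of generation $n+1$ with index $2$ appears. So the particle stopped at time $2$ is still captured.
Now the traps arrive one at a time, and one can take $\mu=1/4$. Then \eqref{eqparam} can be satisfied for any $\rho\in(1,2)$.
\end{remark}

\begin{remark}
Two cases remain undecided. One is that of regular potentials with $\rho=\rho_d$, $d\ge 4$. The other is that of potentials subject
only to \eqref{eqshort}, with $d\ge 2$ and $\rho>1$ in the interval $(4d-2)/(2d+3)\le\rho\le 2d/(d+1)$.
\end{remark}

\section{Examples}
\label{secexam}

We conclude with some models covered by Theorems \ref{thcompl} and \ref{thMarkov}.

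(i) {\it Forcing with several frequencies.} Let $d\le 3$ and
\[
V(t,x)=u_0(x)+\sum_{j=1}^Nu_j(x)\cos(\nu_jt+\om_j),
\]
where the $u_j$ are regular short-range potentials of any size. For arbitrary frequencies $\nu_j$ the scattering operator
is unitary for almost all phases $\om_j$. For $d=1$ the regularity can be dropped. In any dimension it is enough that the $u_j$ be
bounded, measurable and $O(|x|^{-2})$.

(ii) {\it A shaken centre.} Let $d\le 3$ and $V(t,x)=u(x-\xi_t)$, where $u\ne 0$ is regular and short-range and $\xi_t$ is a bounded
stationary process in $\R^d$. Then the wave operators are almost surely complete. If $\xi_t$ is the stationary reflected Brownian motion
in a ball, Theorem \ref{thMarkov} shows that almost surely all states scatter, however small the ball is.

(iii) {\it A fluctuating coupling constant.} Let $d\le 3$ and
\[
V(t,x)=-(1+\ep\xi_t)\jp{x}^{-\rho}, \qquad 1<\rho<2, \quad 0<\ep<1,
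\]
where $\xi_t=\pm 1$ is the stationary telegraph process. At every instant the Hamiltonian has infinitely many bound states.
Nevertheless, by Theorem \ref{thMarkov}, the wave operators are almost surely unitary.

\begin{thebibliography}{99}

\bibitem{Agmon} S. Agmon. Spectral properties of Schr\"odinger operators and scattering theory.
Ann. Scuola Norm. Sup. Pisa (4) {\bf 2} (1975), 151--218.

\bibitem{BeSo} M. Beceanu and A. Soffer. A semilinear Schr\"odinger equation with random potential. arXiv:1903.03451.

\bibitem{Cher} S. E. Cheremshantsev. Asymptotic completeness in the problem of scattering by a Brownian particle.
Math. USSR-Sb. {\bf 65} (1990), 531--559.

\bibitem{FiGo} D. G. de Figueiredo and J.-P. Gossez. Strict monotonicity of eigenvalues and unique continuation.
Comm. Partial Differential Equations {\bf 17} (1992), 339--346.

\bibitem{Hag} G. A. Hagedorn. Semiclassical quantum mechanics I. Comm. Math. Phys. {\bf 71} (1980), 77--93.

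\bibitem{Hel} E. J. Heller. Time-dependent approach to semiclassical dynamics. J. Chem. Phys. {\bf 62} (1975), 1544--1555.

\bibitem{How} J. S. Howland. Scattering theory for Hamiltonians periodic in time.
Indiana Univ. Math. J. {\bf 28} (1979), 471--494.

\bibitem{KiYa} H. Kitada and K. Yajima. A scattering theory for time-dependent long-range potentials.
Duke Math. J. {\bf 49} (1982), 341--376.

\bibitem{Lew} H. R. Lewis. Classical and quantum systems with time-dependent harmonic-oscillator-type Hamiltonians.
Phys. Rev. Lett. {\bf 18} (1967), 510--512.

\bibitem{Mor} C. S. Morawetz. Time decay for the nonlinear Klein--Gordon equation.
Proc. Roy. Soc. London A {\bf 306} (1968), 291--296.

\bibitem{PeVe} B. Perthame and L. Vega. Morrey--Campanato estimates for Helmholtz equations.
J. Funct. Anal. {\bf 164} (1999), 340--355.

\bibitem{Pil} C.-A. Pillet. Asymptotic completeness for a quantum particle in a Markovian short range potential.
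Comm. Math. Phys. {\bf 105} (1986), 259--280.

\bibitem{RS} M. Reed and B. Simon. Methods of Modern Mathematical Physics, Vols. III and IV. Academic Press, 1979 and 1978.

\bibitem{Ros} M. Rosenblum. Perturbation of the continuous spectrum and unitary equivalence.
Pacific J. Math. {\bf 7} (1957), 997--1010.

\bibitem{Schm} W. M. Schmidt. Diophantine Approximation. Lecture Notes in Math. 785, Springer, 1980.

\bibitem{Sof} A. Soffer. A new paradigm for scattering theory of linear and nonlinear waves: review and open problem. arXiv:2408.14269.

\bibitem{SoWu} A. Soffer and X. Wu. Local decay estimates. arXiv:2211.00500.

\bibitem{Yaf} D. R. Yafaev. On the violation of unitarity in time-dependent potential scattering.
Dokl. Akad. Nauk SSSR {\bf 243} (1978), 1150--1153.

\bibitem{Yaj} K. Yajima. Scattering theory for Schr\"odinger equations with potentials periodic in time.
J. Math. Soc. Japan {\bf 29} (1977), 729--743.

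\bibitem{YoKa} T. Yoneyama and K. Kato. Characterization of the ranges of wave operators for Schr\"odinger equations
with time-dependent short-range potentials via wave packet transform. arXiv:1510.03255.

\end{thebibliography}

\end{document}
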